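# The prime orbit theorem for smooth three-dimensional flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotic number of closed orbits of every nonsingular $C^\infty$ flow with positive entropy $h$ on a closed three-manifold. We count all orbits satisfying a fixed exponential nondegeneracy bound. For Reeb flows, and so for the geodesic flow of every smooth metric on a surface of genus at least two, the number of length at most $T$ is asymptotic to $k\,e^{hT}/(hT)$. Here $k$ is the number of ergodic measures of maximal entropy.

## 1. Introduction

Let $\varphi^t$ be the flow of a nowhere vanishing $C^\infty$ vector field $X$ on a closed manifold $M$, with topological entropy $h$. Except in Theorem C and §2, we assume $\dim M=3$ and $h>0$.

A closed orbit $\gamma$ has a length $\ell(\gamma)$, an invariant probability $\mu_\gamma$ and a linearized Poincaré map $P_\gamma$. We consider two families of prime closed orbits:

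- $\mathcal H_\chi$ consists of the *$\chi$-hyperbolic* orbits, whose multipliers satisfy $|\lambda_1|>e^{\chi\ell(\gamma)}$ and $|\lambda_2|<e^{-\chi\ell(\gamma)}$.
- $\mathcal N_K$ consists of the orbits with $|\det(I-P_\gamma)|\ge e^{-K\ell(\gamma)}$. These may be elliptic, attracting, repelling or weakly hyperbolic.

Some restriction is necessary, since nondegenerate orbits can grow superexponentially in number [Kal].

### Previous results

The law $e^{hT}/(hT)$ is due to Margulis [M] for mixing Anosov flows and to Parry and Pollicott [PP] for weakly mixing basic sets. For geodesic flows, versions were proved for certain surfaces with caps by Weaver [W], in rank one by Ricks [R], and for surfaces without conjugate points by Climenhaga, Knieper and War [CKW].

For general three-dimensional flows, the best counting result I know is the lower bound $ce^{hT}/T$ of Lima and Sarig [LS]; see [BCLLY] for $\mathcal H_\chi$. Zang [Z] proved that there are finitely many ergodic measures of maximal entropy (MMEs).

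For $\chi$-hyperbolic points of $C^\infty$ surface diffeomorphisms, Burguet [B2] found the growth rate and Buzzi [Bz] a sharp lower bound. Liao and Tong [LT1, LT2] recently proved the exact asymptotic with an exponential remainder. A remark in [LT2] announces future work on flows, without a statement or proof.

### New results

There are at most countably many ergodic MMEs $\mu_i$ [LS]. Each is either Bernoulli or the product of a Bernoulli flow and a rotation of some period $c_i$, and for Reeb flows each is Bernoulli [LLS, Theorems 1.1 and 1.2]. Let $\omega_i$ be Lebesgue measure on $\mathbb R$ in the first case, and $c_i\sum_{n\in\mathbb Z}\delta_{nc_i}$ in the second.

**Theorem A.** *Let $\mathcal P=\mathcal H_\chi$ with $0<\chi<h$, or $\mathcal P=\mathcal N_K$ with $K\ge0$. The number $k$ of ergodic MMEs is finite. For $\theta\in C_c(\mathbb R)$ and $F\in C(M)$, as $T\to\infty$,*
$$
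\sum_{\gamma\in\mathcal P}\ell(\gamma)e^{-h\ell(\gamma)}\,\theta(\ell(\gamma)-T)\,\mu_\gamma(F)
=\sum_{i=1}^k\mu_i(F)\int\theta(t-T)\,d\omega_i(t)+o(1).\tag{1}
$$
*Hence $\pi(T)=\#\{\gamma\in\mathcal P:\ell(\gamma)\le T\}$ satisfies $\pi(T)\asymp e^{hT}/T$. If every $\mu_i$ is mixing, then*
$$\pi(T)\sim k\,\frac{e^{hT}}{hT}.\tag{2}$$

**Corollary.** *Formula (2) holds for every $C^\infty$ Reeb flow with positive entropy on a closed three-manifold. In particular, it holds for the oriented closed geodesics of every $C^\infty$ metric on a closed surface of negative Euler characteristic.*

For such metrics, $h>0$ by Dinaburg's theorem.

Call a family of orbits *negligible* if, for some $\delta>0$, it has $O(e^{(h-\delta)T})$ members of length at most $T$.

**Theorem B.** *For all $K\ge0$ and $0<\chi<h$, the family $\mathcal N_K\setminus\mathcal H_\chi$ is negligible.*

By suspension, this goes beyond [LT2] even for surface diffeomorphisms, since that paper requires the exponents to be bounded away from zero. We do not obtain an error term in (2).

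**Theorem C.** *Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold of any dimension. For all $K,\alpha>0$ there are $\varepsilon,C>0$ such that every $(n,\varepsilon)$-Bowen ball contains at most $Ce^{\alpha n}$ fixed points of $f^n$ with $|\det(I-Df^n)|\ge e^{-Kn}$.*

This answers Burguet's question [B2, §3] on asymptotic periodic expansiveness in dimension at least three.

### Method

We take the Vere-Jones viewpoint on recurrence from Bobok and Bruin [BB], who study a map with infinitely many branches through the loops at one state $j$ of its transition matrix. If the matrix is recurrent in the sense of Vere-Jones, path counts give an eigenvector with eigenvalue $e^h$. When summable, this eigenvector gives a model of constant slope. For a positive recurrent matrix with MME $\mu$, the same normalization gives
$$m_{jj}(n)\,e^{-hn}\,\mu[j]=\mu([j]\cap\sigma^{-n}[j]).\tag{3}$$

Our argument is loosely analogous, but works without a Markov partition, using a small transverse square as the state. Section 3 proves strong recurrence, which takes the place of summability. Section 5 builds an approximate eigenvector: weights on long loops that scale by $e^{-h\tau}$ when a loop of length $\tau$ is inserted. Section 6 derives the analogue of (3) and applies mixing, as in [M].

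Several other ideas are borrowed. Section 2 uses the methods of Yomdin and Gromov [Y1, Y2, G]. That neutral orbit segments cost entropy is an idea of Buzzi, Crovisier and Sarig [BCS1], adapted to periodic points in [LT2]. The passage to Pesin blocks follows [BCS2]. The closing arguments follow Katok [Kat], and the weights imitate Patterson's construction. Cutting and joining closed orbits is also used in [FSV].

Besides textbook ergodic theory and the results of [LS, LLS] stated above, we use two theorems. Write $\|g\|_r=\max_{1\le j\le r}\sup\|D^jg\|$.

- **Newhouse's theorem** [N]. Entropy is upper semicontinuous on invariant measures. So the set $\mathcal M$ of MMEs is nonempty, compact and convex.
- **The algebraic lemma** [G, B1]. If $P:\mathbb R^d\to\mathbb R^{d'}$ is polynomial of degree at most $r$, then $[0,1]^d\cap\{|P|\le1\}$ is the union of the images of at most $C(r,d,d')$ maps $\psi$ on $[0,1]^d$ with $\|\psi\|_r\le1$ and $\|P\circ\psi\|_r\le1$.

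## 2. Counting at small scales

In this section $M$ has any dimension. Embed it in a Euclidean space and put $f=\varphi^1$. Let $\Psi^t$ be the cocycle induced by $D\varphi^t$ on $N=TM/\mathbb RX\cong X^\perp$. Fix $R>0$ with $\|D\varphi^t\|,\|\Psi^t\|\le e^{R|t|}$.

Let $d_n(x,y)=\max_{0\le j\le n}|f^jx-f^jy|$. Let $\operatorname{cov}(Y,n,\varepsilon)$ be the least number of sets of $d_n$-diameter at most $\varepsilon$ covering $Y$. For every $\alpha>0$,
$$\operatorname{cov}(M,n,\varepsilon)\le C_{\varepsilon,\alpha}e^{(h+\alpha)n}.\tag{4}$$

Given $r$, an *$n$-cell* is a map $g:[0,1]^d\to M$ with $\|f^jg\|_r\le1$ for $0\le j\le n$. Its image has $\operatorname{cov}(\cdot,n,\varepsilon)\le C_\varepsilon$.

**Lemma 1.** *Fix $d$ and $\alpha>0$. For every large $r$ there are $\varepsilon_0,C>0$ with the following property. Let $g$ be a $0$-cell, let $L\ge1$, and let $Z$ be one of the sets*

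*(a) $\{p:d_n(g(p),x)\le\varepsilon_0\}$, for some $x\in M$;*

*(b) $\{p:\|D(f^jg)(p)\|\le L\text{ for }0\le j\le n\}$.*

*Then $g(Z)$ is covered by at most $CL^de^{\alpha n}$ $n$-cells of the form $g\circ\psi$.*

*Proof.* Call $\psi:[0,1]^d\to[0,1]^d$ a *chart* if $\|G\circ\psi\|_r\le\|G\|_r$ for all $G$. Charts satisfy $\|D\psi\|\le1$ and are closed under composition. Any $\psi$ with $\|\psi\|_r$ small enough is a chart.

Fix $q\in\mathbb N$. Suppose $\|g\|_r\le\varepsilon_0$, and put $G=\varepsilon_0^{-1}(f^qg-y)$ with $y\in M$. If $\varepsilon_0$ is small in terms of $q$ and $r$, the chain rule gives $\|G\|_r\le2e^{Rq}$.

We claim that each of the sets $\{|G|\le1\}$ and $\{\|DG\|\le1\}$ is covered by $C_re^{dRq/r}$ charts $\psi$ with $\|G\psi\|_r\le1$. Here $C_r$ does not depend on $q$.

Cut the domain into cubes of side comparable to $e^{-Rq/r}$ and rescale each to unit size. Taylor's formula gives $G=P+E$ with $\deg P<r$ and $\sup|E|+\|E\|_r\le1$. The two sets lie in $\{|P|\le2\}$ and $\{\|DP\|\le2\}$. Apply the algebraic lemma to a fixed multiple of $P$, respectively of $DP$. In both cases $\|P\psi\|_r\le C_r$; in the second case this follows from $D(P\psi)=(DP\circ\psi)D\psi$. Also $\|E\psi\|_r\le C_r$. A further bounded subdivision proves the claim.

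Take $r>2dR/\alpha$, and then $q$ with $C_r\le e^{\alpha q/2}$. Cut the domain of the given $0$-cell into $O(L^d)$ cubes of side at most $\varepsilon_0/L$. After rescaling, $\|g\|_r\le\varepsilon_0$. In case (b), also $\|D(f^jg)\|\le\varepsilon_0$ on $Z$, and composition with charts preserves this bound.

Apply the claim $\lfloor n/q\rfloor$ times in succession, using $y=f^qx,f^{2q}x,\dots$ in case (a). This controls all iterates divisible by $q$. A final bounded subdivision controls the others. ∎

By (4) and part (a), $M$ is covered by $Ce^{(h+2\alpha)n}$ $n$-cells.

**Lemma 2.** *For all $K\ge0$ and $\alpha>0$ there are $\varepsilon,C>0$ such that a set of $d_n$-diameter at most $\varepsilon$ meets at most $Ce^{\alpha n}$ closed orbits, prime or not, with $\ell\in[n,n+1)$ and $|\det(I-P_\gamma)|\ge e^{-K\ell}$.*

*Proof.* Let $d=\dim M$. Take a point $x_0$ of the set and a transversal $S$ of fixed small size, orthogonal to $X$ at $x_0$. Let $\operatorname{pr}$ be the orthogonal projection onto $T_{x_0}M$, and put
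$$\Phi(x,t)=\operatorname{pr}(\varphi^tf^nx-x),\qquad (x,t)\in S\times[-1,2].$$

Suppose $J$ of our orbits meet the set. They give $J$ distinct zeros $(x,\ell-n)$ of $\Phi$ with $d_n(x,x_0)\le C\varepsilon$. At each, $|\det D\Phi|$ is comparable to $|\det(I-P_\gamma)|$. The first two derivatives of $\Phi$ are bounded by $e^{C(n+1)}$.

The inverse function theorem now gives $B>R$, depending only on $K$ and the flow, such that the balls of radius $e^{-B(n+1)}$ about these zeros are disjoint, and the image of each contains the ball of radius $\delta=e^{-2B(n+1)}$ about $0$. This settles bounded $n$.

Take $r$ large and apply Lemma 1(a) to $S$, with $\alpha/2$ in place of $\alpha$. If $\varepsilon$ is small and $n$ is large, our balls lie in $\{d_n(\cdot,x_0)\le\varepsilon_0\}\times[-1,2]$. The first factor is covered by $Ce^{\alpha n/2}$ $n$-cells $g:[0,1]^{d-1}\to S$.

The maps $G(p,t)=\Phi(g(p),t)$ satisfy $\|G\|_r\le C$. Together they take each value of norm less than $\delta$ at least $J$ times. By the area formula,
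$$J\delta^d\le C\sum_g\int_{\{|G|\le\delta\}}|\det DG|.$$

Cut each domain into $O(\delta^{-d^2/r})$ cubes of side comparable to $\delta^{d/r}$ and rescale. On each, $G=P+E$ with $\deg P<r$ and $\|E\|_{C^1}\le C\delta^d$. The cube contributes at most
$$\int_{\{|P|\le C\delta\}}|\det DP|+C\delta^d\le C'\delta^d,$$
by the area formula and Bézout's theorem. Thus $J\le Ce^{\alpha n/2+2Bd^2n/r}$. Take $r>4Bd^2/\alpha$. ∎

Applying Lemma 2 to a unit suspension proves **Theorem C**, since each orbit accounts for at most $n$ fixed points of $f^n$. With (4), the lemma also gives
$$\#\{\gamma\in\mathcal N_K:\ell(\gamma)\le T\}\le e^{(h+o(1))T}.\tag{5}$$

Call a sequence of families $\mathcal F_j\subset\mathcal N_K$ *large* if the lengths in $\mathcal F_j$ lie in $[n_j,n_j+1)$, with $n_j\to\infty$ and $\#\mathcal F_j\ge e^{(h-o(1))n_j}$.

**Lemma 3.** *For a large sequence, every weak limit of $\nu_j=(\#\mathcal F_j)^{-1}\sum_{\gamma\in\mathcal F_j}\mu_\gamma$ is an MME. For every neighbourhood $\mathcal U$ of $\mathcal M$, the family $\{\gamma\in\mathcal N_K:\mu_\gamma\notin\mathcal U\}$ is negligible.*

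*Proof* (as in [B2]). Suppose $\nu_j\to\mu$. Given $\alpha$, take $\varepsilon$ from Lemma 2 and a finite partition $\xi$ of diameter less than $\varepsilon$ with $\mu$-null boundary. Write $\xi^q=\bigvee_{0\le i<q}f^{-i}\xi$.

The atoms of $\xi^{n_j+1}$ have $\nu_j$-measure at most $Ce^{\alpha n_j}/\#\mathcal F_j$. Since $H_{\nu_j}(\xi^q)/q$ is nonincreasing in $q$, we get $H_\mu(\xi^q)/q\ge h-\alpha$ for all $q$. So $\mu\in\mathcal M$.

For the second statement, cover the complement of $\mathcal U$ by finitely many closed convex sets disjoint from $\mathcal M$, and apply the first statement to each. ∎

## 3. Strong recurrence

From now on $\dim M=3$ and $h>0$. Put $A=\lceil3R/h\rceil+1$. Let $Y_m$ be the set of points $y$ admitting a unit vector $v\in N_y$ with
$$|\Psi^tv|\le2e^R\qquad(-Am\le t\le m).$$
This failure of hyperbolicity costs a definite amount of entropy.

**Lemma 4.** *For every $\varepsilon>0$ and all large $m$,*
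$$\operatorname{cov}(f^{-Am}Y_m,(A+1)m,\varepsilon)\le e^{(A+1/2)hm}.$$

*Proof.* Since $D\varphi^tX=X$, every tangent vector $w$ with class $\bar w\in N$ satisfies
$$|D\varphi^tw|\le C|w|+C(1+|t|)\max_{t'\text{ between }0\text{ and }t}|\Psi^{t'}\bar w|.\tag{6}$$
Fix a small $\alpha>0$ and split $Y_m$ in two.

*First part: $\|\Psi^{-t}_y\|\ge e^{Rm}$ for some $t\in[0,Am]$.* Cover $M$ by $Ce^{(h+2\alpha)Am}$ $Am$-cells $g$, and put $G=f^{Am}g$. Suppose $y=G(p)$, and let $w$ be the image of a unit vector under $DG(p)$.

Write $\bar w=a v+bv^\perp$ in an orthonormal basis. Then $|a|\le1$ and $|\Psi^{-t}\bar w|\le e^R$, whereas $|\Psi^{-t}v^\perp|\ge e^{Rm}-2e^R$. Hence $|b|\le Ce^{-Rm}$, and so $|\Psi^{t'}\bar w|\le C$ for $0\le t'\le m$.

By (6), $\|D(f^jG)(p)\|\le Cm$ for $0\le j\le m$. Lemma 1(b), applied to each $G$, bounds the covering number of this part by
$$C_\varepsilon m^3e^{(h+2\alpha)Am+\alpha m}.$$

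*Second part: the remaining points.* By (6), $\|Df^{-j}(y)\|\le Cme^{Rm}$ for $0\le j\le Am$. Apply Lemma 1(b) to $f^{-1}$ for the past of $y$, and (4) for its future. The covering number is at most
$$C_\varepsilon m^3e^{3Rm+\alpha Am+(h+\alpha)m}.$$

Since $3R+h\le Ah$, the lemma follows for small $\alpha$. ∎

Let $v\in N\otimes\mathbb C$ be an eigenvector of $P_\gamma$ with eigenvalue $|\lambda|\ge1$. The function $\phi(t)=\log|\Psi^tv|$ is $R$-Lipschitz and satisfies $\phi(t+\ell)=\phi(t)+\log|\lambda|$.

Call $t$ a *record* if $\phi\le\phi(t)$ on $(-\infty,t]$. The records form a nonempty closed $\ell$-periodic set. Call its complementary intervals *gaps*. If $(a,a+b)$ is a gap, then $b\le\ell$ and $\phi\le\phi(a)$ on $(-\infty,a+b]$.

**Lemma 5.** *For every $\eta>0$ there is $L$ such that the following family is negligible: the orbits in $\mathcal N_K$ having such an eigenvector whose gaps longer than $L$ fill a proportion at least $\eta$ of the period.*

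*Proof.* Put $\alpha=h\eta/(300A)$ and take $\varepsilon$ from Lemma 2. Let $L=8Am_0$, with $m_0$ a large integer. Consider an orbit of the family with $\ell\in[n,n+1)$.

To each long gap $(a,a+b)$ attach the arc $[a-b/4,a+b/4]$ in $\mathbb R/\ell\mathbb Z$. Select disjoint arcs greedily, longest first. The intervals $[a-b/2,a+3b/2]$ belonging to the selected gaps cover all long gaps. So the selected gaps have $\sum b\ge\eta\ell/2$.

Place the time origin, at a point $x\in\gamma$, outside the selected arcs. For each selected gap put $m=\lfloor b/(8A)\rfloor\ge m_0$. The windows
$$[\lfloor a\rfloor-Am,\ \lfloor a\rfloor+m]$$
are disjoint and lie in $[0,n]$, and $\sum m\ge\eta n/(32A)$. The real or imaginary part of $\Psi^{\lfloor a\rfloor}v$ shows that $f^{\lfloor a\rfloor}x\in Y_m$.

For large $m_0$ and $n$, there are at most $e^{\alpha n}$ possible systems of windows. Fix one. Use Lemma 4 on the windows and (4) between them. The possible points $x$ are then covered by at most
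$$C_{\varepsilon,\alpha}^{\,n/m_0+1}\exp\Big((h+\alpha)n-\frac{h\eta n}{64A}\Big)$$
sets of $d_n$-diameter at most $\varepsilon$. For large $m_0$ the prefactor is $O(e^{\alpha n})$. Lemma 2 bounds the number of orbits by $Ce^{(h+4\alpha-h\eta/(64A))n}$, and $4\alpha<h\eta/(64A)$. ∎

The time-reversed statement also holds, because reversing the flow sends $\mathcal N_K$ into $\mathcal N_{K+2R}$.

Fix $0<\chi<\kappa<\chi_1<h$, and $\beta\in(0,\chi_1)$ with $\beta(1+R/(\chi_1-\beta))\le\kappa$. For $H\ge1$, the *Pesin block* $\Lambda_H$ consists of the points $x$ whose orbit carries an invariant splitting into lines $N=E^u\oplus E^s$ with
$$\|\Psi^{t'}|E^s(\varphi^tx)\|,\ \|\Psi^{-t'}|E^u(\varphi^tx)\|\le He^{-\chi_1t'+\beta|t|}\qquad(t\in\mathbb R,\ t'\ge0).$$

Push unit vectors of $E^u(\varphi^tx)$ and $E^s(\varphi^tx)$ forward for the time $t'$ given by $e^{(\chi_1-\beta)t'}=2He^{\beta|t|}$. Their lengths become at least $2$ and at most $1/2$. So their initial angle is at least $e^{-Rt'}$. The projections $\Pi^u,\Pi^s$ of the splitting therefore satisfy
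$$\|\Psi^{t'}\Pi^s(\varphi^tx)\|,\ \|\Psi^{-t'}\Pi^u(\varphi^tx)\|\le C_He^{-\chi_1t'+\kappa|t|}.\tag{7}$$

The set $\Lambda_H$ is compact, and its splitting is unique and continuous. By Ruelle's inequality, the exponents of $\Psi$ satisfy $\lambda^s\le-h$ and $\lambda^u\ge h$ almost everywhere for any MME. By Oseledets–Pesin theory, $\bigcup_H\Lambda_H$ has full measure for every MME.

**Proposition 6.** *For every $\eta>0$ there is $H$ such that $\{\gamma\in\mathcal N_K:\mu_\gamma(\Lambda_H)<1-\eta\}$ is negligible.*

*Proof.* Otherwise there is a large sequence $\mathcal F_j$ whose members satisfy $\mu_\gamma(\Lambda_j)<1-\eta$. Passing to subfamilies and a subsequence, we may assume that all its orbits have the same one of three types: both multipliers of modulus $\ge1$, both of modulus $\le1$, or saddle. By Lemma 3 we may assume $\nu_j\to\mu\in\mathcal M$.

Choose a complex eigenline for each of the two multipliers of each orbit; the two lines may coincide. This gives two invariant lifts of $\nu_j$ to the compact bundle $\mathbb P(N\otimes\mathbb C)$. We may assume that both converge.

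Consider a lift whose multipliers have modulus at least $1$. At records, and in gaps of length at most $L$, the eigenline belongs to the closed set
$$\{[v]:|\Psi^{-t}v|\le e^{RL}|v|\text{ for all }t\ge0\}.$$
Negligible families make up a vanishing proportion of $\mathcal F_j$. So by Lemma 5, the limit measure of this set tends to $1$ as $L\to\infty$. By Oseledets' theorem the limit is carried by $E^u$. Symmetrically, multipliers of modulus at most $1$ give a limit carried by $E^s$.

The integrals of $\log(|\Psi^1v|/|v|)$ against the two lifts add up to $\int\log|\det\Psi^1|\,d\nu_j$. This tends to $\int(\lambda^u+\lambda^s)\,d\mu$. For the first two types it would also tend to $2\int\lambda^u\,d\mu$ or to $2\int\lambda^s\,d\mu$, which is impossible. So the orbits are saddles, and their unstable and stable lifts converge to those of $\mu$.

Fix $\chi_2\in(\chi_1,h)$ and $\alpha>0$ with $2(R+\chi_2)\alpha\le\min(\beta,\chi_2-\chi_1)$. Let $B_j$ be the set of points on orbits of $\mathcal F_j$ where
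$$\max(\|\Psi^{n_0}|E^s\|,\|\Psi^{-n_0}|E^u\|)\ge e^{-\chi_2n_0}.$$
By the convergence of the lifts, we can fix $n_0$ so that $\nu_j(B_j)<\alpha\eta/2$ for all large $j$.

Apply the maximal ergodic inequality in both time directions. On a set of $\nu_j$-measure greater than $1-\eta$, the orbit of $x$ spends time at most $\alpha t$ in $B_j$ during each of $[0,t]$ and $[-t,0]$, for all $t>0$. For such $x$, put $\phi(t)=\log\|\Psi^t|E^s(x)\|$. For $t'\ge0$,
$$
\begin{aligned}
\phi(t+t')-\phi(t)&\le Rn_0+\int_t^{t+t'}\frac{\phi(u+n_0)-\phi(u)}{n_0}\,du\\
&\le Rn_0-\chi_2t'+(R+\chi_2)\alpha(2|t|+t')\\
&\le Rn_0-\chi_1t'+\beta|t|.
\end{aligned}
$$
The same holds for $E^u$ in reverse time. Thus $\nu_j(\Lambda_H)>1-\eta$ for $H=e^{Rn_0}$, a contradiction once $j\ge H$. ∎

A closed orbit meeting $\Lambda_H$ is $\chi$-hyperbolic. This proves **Theorem B**.

## 4. Closing and joining passages

Fix $z\in\Lambda_H$ and a small transversal $S$ through $z$, and identify $T_xS$ with $N_x$. Take coordinates $(x^u,x^s)$ on $S$, centred at $z$, with axes tangent to $E^u(z)$ and $E^s(z)$. Let $Q_\rho=[-\rho,\rho]^2\subset S$.

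A *passage* is a pair $(x,\tau)$ with $\tau>0$ and $x,\varphi^\tau x\in S$. It is *closed* if $\varphi^\tau x=x$. A *cycle* is either one closed passage or an ordered pair of passages, each starting where the other ends.

A passage $(x',\tau')$ is *$\sigma$-close* to $(x,\tau)$ if $|\tau'-\tau|\le\sigma$ and, for some $|t_*|\le\sigma$,
$$|\varphi^{t+t_*}x'-\varphi^tx|\le\sigma e^{-\kappa\min(t,\tau-t)}\qquad(0\le t\le\tau).$$
For $\sigma\le1$, this relation is symmetric and transitive up to multiplying $\sigma$ by a constant.

Given $\rho$ and $\tau_0$, a passage is *regular* if $\tau\ge\tau_0$ and both endpoints lie in $Q_\rho\cap\Lambda_{2H}$.

**Lemma 7.** *There are $C_1,\sigma_0>0$ such that the following holds for each $\eta\in(0,1)$, if $\rho$ is small enough and $\tau_0$ is large enough. Let one or two regular passages be given.*

1. *There is a cycle with endpoints in $Q_{(1+\eta)\rho}$ whose passages are respectively $C_1\rho$-close to the given ones. It traces a $\chi$-hyperbolic orbit, possibly several times.*
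2. *It is the only cycle with endpoints in $Q_{2\rho}$ whose passages are respectively $\sigma_0$-close to the given ones.*

*Proof.* Let $(x,\tau)$ be regular, with endpoint $y=\varphi^\tau x$. Put $n=\lceil\tau\rceil$, $t_j=j\tau/n$ and $\bar t_j=\min(t_j,\tau-t_j)$.

Take normal disks through the points $\varphi^{t_j}x$, parametrized by the fibres of $N$. For $j=0,n$ use $S$ instead, parametrized affinely in its coordinates. The successive Poincaré maps are
$$\xi_{j+1}=\Psi^{\tau/n}\xi_j+\mathcal R_j(\xi_j),\qquad \mathcal R_j(0)=0,\quad\|D\mathcal R_j(\xi)\|\le C|\xi|.$$

Put $\|\xi\|=\max_je^{\kappa\bar t_j}|\xi_j|$. For small $\sigma$, a $\sigma$-close passage gives a solution with $\|\xi\|\le C\sigma$. Conversely, a small solution gives a $C\|\xi\|$-close passage: its transit times are $\tau/n+O(|\xi_j|)$, and we choose $t_*$ to synchronize the two orbits in the middle.

For $(a,b)\in[-2\rho,2\rho]^2$, we seek a solution with initial $s$-coordinate $b$ and final $u$-coordinate $a$. Let $v_s\in E^s(x)$ have $s$-coordinate $1$, and let $v_u\in E^u(y)$ have $u$-coordinate $1$. By variation of constants, the problem is equivalent to $\xi=\mathcal T(\xi)$, where
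$$
\begin{aligned}
\mathcal T(\xi)_j={}&\big(b-x^s-(\Pi^u\xi_0)^s\big)\Psi^{t_j}v_s+\big(a-y^u-(\Pi^s\xi_n)^u\big)\Psi^{t_j-\tau}v_u\\
&+\sum_{0\le i<j}\Psi^{t_j-t_{i+1}}\Pi^s\mathcal R_i(\xi_i)-\sum_{j\le i<n}\Psi^{t_j-t_{i+1}}\Pi^u\mathcal R_i(\xi_i).
\end{aligned}
$$

Apply (7) from the nearer endpoint of the passage, and use the continuity of the splitting on $\Lambda_{2H}$. On the ball $\|\xi\|\le\sigma$ this gives
$$\|\partial\mathcal T_j/\partial\xi_i\|\le C(\sigma+o(1))e^{-\chi_1|t_i-t_j|},$$
where $o(1)\to0$ as $\rho\to0$, uniformly in the passage. Since $\kappa<\chi_1$, the operator $D\mathcal T$ has norm at most $C(\sigma+o(1))$ for each of the three sup norms with weights
$$e^{\kappa\bar t_j},\qquad e^{\kappa t_j},\qquad e^{\kappa(\tau-t_j)}.$$
Also $\|\mathcal T(0)\|\le C\rho$. So $\mathcal T$ has a unique fixed point in a ball of fixed radius, and this point has norm at most $C\rho$.

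Let $U(a,b)$ be the initial $u$-coordinate of this solution, and $V(a,b)$ its final $s$-coordinate. Differentiating the fixed point equation gives $\partial_b\xi=(\Psi^{t_j}v_s)_j+o(1)$ in the second norm, and $\partial_a\xi=(\Psi^{t_j-\tau}v_u)_j+o(1)$ in the third. Hence
$$|\partial_bU|+|\partial_aV|=o(1),\qquad|\partial_aU|+|\partial_bV|\le Ce^{-\kappa\tau}.\tag{8}$$
For small $\rho$ and large $\tau_0$, the map $(U,V)$ is thus $\eta/3$-Lipschitz in the maximum norm. It sends $(y^u,x^s)$ to $(x^u,y^s)$, so it maps $Q_{2\rho}$ into $Q_{(1+\eta)\rho}$.

The endpoints $p_i$ of the desired cycle, indexed cyclically, must satisfy
$$p_i^u=U_i(p_{i+1}^u,p_i^s),\qquad p_{i+1}^s=V_i(p_{i+1}^u,p_i^s).$$
The contraction principle gives existence and uniqueness.

Finally, the Poincaré map along a passage sends $(U(a,b),b)$ to $(a,V(a,b))$. By (8), its derivative preserves the cone $|v^s|\le|v^u|$ and expands it by at least $ce^{\kappa\tau}$. The inverse does the same for the opposite cone. As $\kappa>\chi$, this gives $\chi$-hyperbolicity for large $\tau_0$. ∎

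## 5. Weights of constant slope

Lengths of closed orbits are bounded below. So $\mathcal H_\chi\subset\mathcal N_{K'}$ for some $K'$, and all but finitely many members of $\mathcal H_\chi$ lie in $\mathcal N_0$. After adding finitely many orbits to $\mathcal P$ and enlarging $K$, we may assume
$$\mathcal H_\chi\subset\mathcal P\subset\mathcal N_K.$$

Let $\widetilde{\mathcal P}$ consist of the orbits of $\mathcal P$ and their multiple covers, with $\ell$ the total length. By (5), the nonprime members form a negligible family. For $\gamma\in\widetilde{\mathcal P}$, let $\delta_\gamma$ be the time measure on the underlying prime orbit.

An invariant measure $\nu$ has the form $\nu^S\times dt$ in a flow box over $S$. The measure $\delta_\gamma^S$ counts the points $x\in\gamma\cap S$, or equivalently the closed passages $(x,\ell(\gamma))$.

Fix an ergodic MME $\mu$, and define the discrepancy
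$$\Delta(\gamma)=\ell(\gamma)\sup_{\operatorname{Lip}F\le1}|\mu_\gamma(F)-\mu(F)|.$$

**Lemma 8.** *Let $\eta$ and $H$ be as in Proposition 6. There are weights $W_j:\widetilde{\mathcal P}\to(0,\infty)$ for which $\nu_j=\sum_\gamma W_j(\gamma)\delta_\gamma$ are probability measures, and:*

1. *$\nu_j\to\mu$, $\ \limsup_j\nu_j(M\setminus\Lambda_H)\le\eta$, and $W_j(\gamma)\to0$ for each $\gamma$.*
2. *For all $\gamma,\gamma'$, of lengths $\ell,\ell'$,*
$$\Big|\log\frac{W_j(\gamma')}{W_j(\gamma)}+h(\ell'-\ell)\Big|\le\frac{|\ell'-\ell|+|\Delta(\gamma')-\Delta(\gamma)|}{j}.$$

*Proof.* We first show that, for each $\alpha>0$ and all large $L$,
$$\#\{\gamma\in\widetilde{\mathcal P}:|\ell(\gamma)-L|+\Delta(\gamma)\le\alpha L\}\ge e^{(h-2\alpha)L}.\tag{9}$$

Let $B_L(x,\varepsilon)$ be the Bowen ball of the flow. The function $\liminf_L-\frac1L\log\mu(B_L(x,\varepsilon))$ is nonincreasing along orbits, so it is almost everywhere constant. By the Brin–Katok formula, it exceeds $h-\alpha$ for some $\varepsilon>0$.

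Take a block $\Lambda_{H'}$ of positive measure and a point $z$ in the support of $\mu|\Lambda_{H'}$. For $\rho\ll\varepsilon$, the set $E=Q_\rho\cap\Lambda_{2H'}$ has $\mu^S(E)>0$. By the ergodic theorem and Egorov's theorem, there is a set of positive measure of points $\varphi^tx$, with $x\in E$ and $|t|\le\rho$, on which the following hold uniformly for large $L$:

- $\mu(B_L(\varphi^tx,\varepsilon))\le e^{-(h-\alpha)L}$;
- $x$ returns to $E$ at a time in $[L,L+o(L)]$, along a segment whose empirical measure is $o(1)$-close to $\mu$.

Close these passages by Lemma 7. Points giving the same closed passage lie in the $\varepsilon$-Bowen ball of any one of them. So we obtain at least $ce^{(h-\alpha)L}$ closed passages. Each orbit accounts for $O(L)$ of them, which proves (9).

Now fix $j\ge2$ and consider the measure
$$\sum_{\gamma\in\widetilde{\mathcal P}}\exp\Big(-h\ell(\gamma)-\frac{|\ell(\gamma)-L|+\Delta(\gamma)}{j}\Big)\delta_\gamma .$$
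Its mass is finite by (5), and at least $e^{-o(L)}$ by (9).

By (5), the orbits with $|\ell-L|+\Delta>L/j$ contribute at most $e^{-L/(2j^2)+o(L)}$. A negligible family contributes at most $C\sum_n(n+1)e^{-\delta n-|n-L|/j}$, which is also exponentially small in $L$.

Choose $L=L_j\ge j$ so that the former orbits and the exceptional family of Proposition 6 together carry a fraction at most $1/j$ of the mass. Normalizing gives $W_j$. ∎

## 6. Proof of Theorem A

We may assume $\theta\ge0$ and $\theta\not\equiv0$. Put
$$\mathfrak m_T=\sum_{\gamma\in\widetilde{\mathcal P}}e^{-h\ell(\gamma)}\theta(\ell(\gamma)-T)\,\delta_\gamma,\qquad I_i(T)=\int\theta(t-T)\,d\omega_i(t).$$
A negligible family contributes mass $o(1)$ to $\mathfrak m_T$.

Take any sequence $T_n\to\infty$, and let $b_n=1/\max(1,\mathfrak m_{T_n}(M))$. Along a subsequence,
$$b_n\to b,\qquad b_n\mathfrak m_{T_n}\to\mathfrak m,\qquad I_i(T_n)\to I_i\quad\text{for all }i.$$
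By Lemma 3, $\mathfrak m$ is a multiple of an MME. So $\mathfrak m=\sum_ia_i\mu_i$ with $0\le a_i\le1$. The main task is to prove
$$a_i=b\,I_i.\tag{10}$$

Fix $i$ and drop it from the notation. Let $0<\eta<1/10$. The constants in $O(\eta)$ will depend only on $\theta$ and $\omega$. Let $\vartheta:M\to\mathbb R/c\mathbb Z$ be the rotation factor of $\mu$, with $\vartheta=0$ in the Bernoulli case.

### Step 1: choice of the square

Let $\theta^+(t)$ and $\theta^-(t)$ be the maximum and minimum of $\theta$ on $[t-\varepsilon,t+\varepsilon]$. By uniform continuity, we can fix $\varepsilon>0$ so that
$$\Big|\int\theta^\pm(t-T')\,d\omega(t)-I(T)\Big|\le\eta\qquad\text{whenever }|T-T'|\le\varepsilon.\tag{11}$$

Take $\Lambda=\Lambda_H$ from Proposition 6 and $\nu_j$ from Lemma 8. Since $\Lambda$ is closed, $\mu(\Lambda)\ge1-\eta$. Along subsequences, the restrictions of $\nu_j$ and $b_n\mathfrak m_{T_n}$ to $M\setminus\Lambda$ converge to measures $\nu'\le\mu$ and $\mathfrak m'$, each of mass at most $\eta$. Put
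$$\zeta=\nu'+\mathfrak m'+(\mathfrak m-a\mu).$$
The last summand is nonnegative and singular to $\mu$. So $d\zeta/d\mu\le4\eta$ on a set of $\mu$-measure at least $1/2$.

Choose $z\in\Lambda$ in this set, with two further properties that hold $\mu$-almost everywhere. First, $z$ is a Lebesgue point of $\zeta$ and of $\vartheta$ with respect to $\mu$. Second, $\mu(B(z,\rho))\ge\rho^4$ for small $\rho$.

Take $S$ as in §4, and put $\Omega_\rho=\varphi^{[-\rho,\rho]}Q_\rho$ and $\rho'=(1+\eta)\rho$. The function $G(t)=-\log\mu(\Omega_{e^{-t}})$ is nondecreasing and at most $4t+O(1)$. For each $u>0$, the set of $t$ with $G(t)-G(t-u)>20u$ therefore has upper density at most $1/5$.

Apply this with $u=\log(1+\eta)$, and with a fixed $u$ so large that $\Omega_{e^u\rho}$ contains a ball about $z$ containing $\Omega_{2\rho}$. The second choice transfers the Lebesgue point properties from balls to boxes. We obtain arbitrarily small $\rho$ with
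$$
\begin{gathered}
\mu(\Omega_{\rho'})\le(1+\eta)^{20}\mu(\Omega_\rho),\qquad\zeta(\Omega_{\rho'})\le5\eta\,\mu(\Omega_{\rho'}),\\
\mu\{x\in\Omega_{\rho'}:|\vartheta(x)-\vartheta(z)|>\varepsilon/2\}\le\eta\,\mu(\Omega_{\rho'}).
\end{gathered}\tag{12}
$$
Avoiding countably many values, we also make $\partial Q_\rho$ and $\partial Q_{\rho'}$ null for $\mu^S+\mathfrak m^S$. Fix such a $\rho$, small enough for Lemma 7 and with $(C_1+2)\rho\ll\min(\varepsilon,\sigma_0,\eta/h)$. Fix $\tau_0$ as in that lemma.

Write
$$Q=Q_\rho,\qquad Q'=Q_{\rho'},\qquad Q^*=Q\cap\Lambda_{2H},\qquad q=\mu^S(Q)>0,$$
and $\widehat E=\varphi^{[-\rho,\rho]}E$ for $E\subset Q'$. Since $\rho$ is small, $\widehat Q\cap\Lambda\subset\widehat{Q^*}$. Weak convergence and (12) give, for $E=Q^*$ and $E=Q'$ and all large $j,n$,
$$\nu_j^S(E)=(1+O(\eta))q,\qquad b_n\mathfrak m_{T_n}^S(E)=(a+O(\eta))q.\tag{13}$$

### Step 2: mixing

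For $T=T_n$, define
$$\mathcal C_j^\pm(E)=\frac1{4\rho^2}\int\theta^\pm(t-T)\,\nu_j(\widehat E\cap\varphi^{-t}\widehat E)\,dt.$$

The Bernoulli factor of $\mu$ is mixing. So for $F,F'\in L^\infty(\mu)$, as $T\to\infty$,
$$
\begin{aligned}
&\int\theta^\pm(t-T)\,\mu(F\cdot F'\circ\varphi^t)\,dt\\
&\quad=\iint F(x)F'(y)\Big[\int\theta^\pm(t+\vartheta(y)-\vartheta(x)-T)\,d\omega(t)\Big]d\mu(x)\,d\mu(y)+o(1).
\end{aligned}\tag{14}
$$
The bracket is bounded. By (11) and (12), it is within $\eta$ of $I(T)$ for all but a fraction $O(\eta)$ of the pairs in $\widehat{Q'}\times\widehat{Q'}$.

For fixed $t$, the numbers $\nu_j(\widehat{Q'}\cap\varphi^{-t}\widehat{Q'})$ converge to $\mu(\widehat{Q'}\cap\varphi^{-t}\widehat{Q'})$. By invariance of $\nu_j$,
$$
\liminf_j\nu_j(\widehat{Q^*}\cap\varphi^{-t}\widehat{Q^*})\ge\mu(\widehat Q\cap\varphi^{-t}\widehat Q)-\nu'(\widehat Q\cap\varphi^{-t}\widehat Q)-\nu'(\widehat Q\cap\varphi^{t}\widehat Q).
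$$
Formula (14) applies to all these terms, since $\nu'$ has bounded density. Moreover $\nu'(\widehat Q)=O(\eta)\mu(\widehat Q)$. Therefore
$$
\begin{aligned}
\limsup_n\limsup_j\mathcal C_j^+(Q')&\le(I+O(\eta))q^2,\\
\liminf_n\liminf_j\mathcal C_j^-(Q^*)&\ge(I-O(\eta))q^2.
\end{aligned}\tag{15}
$$

### Step 3: the renewal inequalities

We claim that for each fixed large $T=T_n$, as $j\to\infty$,
$$\mathfrak m_T^S(Q^*)\,\nu_j^S(Q^*)\le(1+\eta)\,\mathcal C_j^+(Q')+o(1),\tag{16}$$
$$\mathcal C_j^-(Q^*)\le(1+\eta)\,\mathfrak m_T^S(Q')\,\nu_j^S(Q')+o(1).\tag{17}$$
These are the two halves of (3).

The product $\mathfrak m_T^S(E)\nu_j^S(E)$ is a sum over pairs of closed passages based in $E$, tracing orbits $\gamma_1,\gamma_2\in\widetilde{\mathcal P}$. A pair contributes
$$e^{-h\ell(\gamma_1)}\theta(\ell(\gamma_1)-T)\,W_j(\gamma_2).$$

The quantity $\mathcal C_j^\pm(E)$ is a sum over orbits $\gamma\in\widetilde{\mathcal P}$ and passages $(x,\tau)$ on $\gamma$ with endpoints in $E$. Such a term contributes $W_j(\gamma)$ times an average of $\theta^\pm(\cdot-T)$ over $[\tau-2\rho,\tau+2\rho]$.

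Orbits $\gamma$ or $\gamma_2$ of bounded length contribute $o(1)$, so we discard them from the left sides. For long $\gamma$, adding the complementary passage identifies $(\gamma,x,\tau)$ with a cycle of two passages.

To prove (16), join the two closed passages by Lemma 7. This gives a cycle with endpoints in $Q'$, tracing some $\gamma\in\widetilde{\mathcal P}$. The operation is injective. Indeed, two regular closed passages that are $C_1\rho$-close to the same passage are $\sigma_0$-close to each other, so they coincide by Lemma 7(2).

To prove (17), start with a cycle of two passages with endpoints in $Q^*$, tracing $\gamma$. Close each passage separately, obtaining $\gamma_1$ and $\gamma_2$. Two cycles with the same image are $\sigma_0$-close, so this operation is also injective by Lemma 7(2).

It remains to compare weights. In both operations,
$$|\ell(\gamma)-\ell(\gamma_1)-\ell(\gamma_2)|\le2C_1\rho,\qquad|\tau-\ell(\gamma_1)|\le C_1\rho.$$
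For $1$-Lipschitz $F$, the integrals of $F-\mu(F)$ along close passages differ by $O(1)$, uniformly in their length. Hence $|\Delta(\gamma)-\Delta(\gamma_2)|\le C(T+1)$. Lemma 8(2) gives
$$\Big|\log\frac{W_j(\gamma)}{e^{-h\ell(\gamma_1)}W_j(\gamma_2)}\Big|\le2hC_1\rho+\frac{C(T+1)}j,$$
which is less than $\log(1+\eta)$ for large $j$. Finally, since $(C_1+2)\rho\le\varepsilon$,
$$\theta^-(t-T)\le\theta(\ell(\gamma_1)-T)\le\theta^+(t-T)\qquad(|t-\tau|\le2\rho).$$
Summing proves (16) and (17).

### Step 4: conclusion

Multiply (16) and (17) by $b_n$. Let $j\to\infty$ and then $n\to\infty$. By (13) and (15), $|a-bI|=O(\eta)$. The numbers $a,b,I$ do not depend on $\eta$, so (10) follows.

If $b=0$, then $\mathfrak m(M)=1$, whereas (10) gives $\mathfrak m=0$. So $b>0$, and
$$\mathfrak m_{T_n}\to\sum_iI_i\mu_i.$$

The initial sequence was arbitrary, so $B=\limsup_T\mathfrak m_T(M)$ is finite. For any finite set $J$ of indices, it also follows that $\limsup_T\sum_{i\in J}I_i(T)\le B$. Each function $I_i(T)$ has mean value $\int\theta$, so $\#J\le B/\int\theta$. Thus $k$ is finite, and (1) follows.

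Let $\Sigma=\sum_{\gamma\in\mathcal P}\ell(\gamma)e^{-h\ell(\gamma)}\delta_{\ell(\gamma)}$, a measure on $\mathbb R$. Then
$$Te^{-hT}\pi(T)=\int_{(0,T]}\frac Tt\,e^{h(t-T)}\,d\Sigma(t).$$
By (1), $\Sigma$ has bounded mass on unit intervals. Its mass on $[T-L,T]$ is bounded below for a suitable fixed $L$ and all large $T$. Also $T/t\le1+(T-t)/\ell_{\min}$ on the domain of integration, where $\ell_{\min}>0$ is the least orbit length. Hence $\pi(T)\asymp e^{hT}/T$.

If all $\mu_i$ are mixing, the translates $\Sigma(\cdot+T)$ converge vaguely to $k$ times Lebesgue measure. The integral then tends to $k\int_{-\infty}^0e^{hu}\,du=k/h$. This proves (2). ∎
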